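\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\LP}{\mathcal L}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\artanh}{artanh}

\title[Statistical cluster points of normalized prime gaps]
{Two thirds of the positive reals are statistical cluster points of normalized prime gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p_n$ be the $n$th prime. We prove unconditionally that, for any reals $\beta_1\le\beta_2\le\beta_3$ and any $\epsilon>0$, a positive proportion of the numbers $(p_{n+1}-p_n)/\log p_n$ lie within $\epsilon$ of one of the differences $\beta_j-\beta_i$, $i<j$. Consequently at least two thirds of the positive reals are limit points of this sequence, in the strong sense that each of their neighbourhoods is visited with positive upper density. Also, every interval $(\alpha,\beta)$ with $\beta>2\alpha\ge0$ contains a positive proportion of the normalized gaps.
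\end{abstract}

\maketitle

\section{Introduction}

Let $p_n$ be the $n$th prime and put $d_n=p_{n+1}-p_n$. Cram\'er's model predicts that $d_n/\log p_n$ is exponentially distributed, and Gallagher \cite{Gal} derived this from a uniform prime tuples conjecture. In particular, every interval in $[0,\infty)$ should contain a positive proportion of the normalized gaps. Even the weaker conjecture of Erd\H os \cite{Erd}, that the set $\LP$ of limit points of $d_n/\log p_n$ is $[0,\infty]$, is open. The only known elements of $\LP$ are $\infty$ (Westzynthius \cite{Wes}) and $0$ (Goldston, Pintz and Y{\i}ld{\i}r{\i}m \cite{GPY}).

Hildebrand and Maier \cite{HM} showed that $\LP$ has positive lower density. Banks, Freiberg and Maynard \cite{BFM} proved that among any nine reals some two differ by an element of $\LP$, which gives lower density at least $1/8$. Pintz \cite{Pin} obtained five reals and density $1/4$. Merikoski \cite{Mer} obtained four reals and density $1/3$, and Lin has raised this density to $25/74$ (see \cite[\S1]{Lau}). More is known conditionally. Benatar \cite{Ben} reached density $2/3$ under a form of the Elliott--Halberstam conjecture with exponent above $2/3$. Under the full conjecture, Lau \cite{Lau} showed that every interval contains a positive proportion of the normalized gaps. He adapted the weights with which OpenAI \cite{OAI} proved that $d_n>C\log p_n$ for a positive proportion of $n$.

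We show unconditionally that three reals suffice, and that the resulting gaps form a positive proportion of all gaps.

\begin{theorem}\label{thm:main}
Let $\beta_1\le\beta_2\le\beta_3$ be real numbers and let $\epsilon>0$. There is a constant $c>0$ such that, for all sufficiently large $X$,
\[
 \#\Big\{n\le X:\ \min_{1\le i<j\le3}\Big|\frac{d_n}{\log p_n}-(\beta_j-\beta_i)\Big|<\epsilon\Big\}\ge cX.
\]
\end{theorem}

Let $\LP^*\subseteq\LP$ be the set of \emph{statistical cluster points}. These are the $\beta\in[0,\infty)$ such that $\{n:|d_n/\log p_n-\beta|<\epsilon\}$ has positive upper density for every $\epsilon>0$.

\begin{corollary}\label{cor}
We have
\begin{align}
 \meas(\LP^*\cap[0,T])&\ge(\tfrac23-o(1))T\qquad(T\to\infty),\label{eq:23}\\
 \meas(\LP^*\cap[0,T])&\ge T/2\qquad(T>0).\label{eq:12}
\end{align}
If $\beta>2\alpha\ge0$, then $\{n:\alpha<d_n/\log p_n<\beta\}$ has positive lower density.
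\end{corollary}

\begin{proof}
For the last assertion, apply Theorem \ref{thm:main} to $0,t,2t$ with $\alpha<t<\beta/2$.

The set $S=(0,\infty)\setminus\LP^*$ is open, and we may suppose that it is nonempty. Theorem \ref{thm:main}, applied to $0,s,s+s'$, shows that $s,s'\in S$ implies $s+s'\notin S$. Thus for $t\in S$ the sets $S$ and $t-S$ are disjoint, so $\meas(S\cap[0,t])\le t/2$. Letting $t$ tend to $\sup(S\cap[0,T])$, if this set is nonempty, gives \eqref{eq:12}.

Eberhard, Green and Manners \cite[Theorem 6.2]{EGM} proved that an open set $A\subseteq[0,1]$ with $\meas(A-A)\le4\meas A-\epsilon$ has density at least $\frac12+\frac\epsilon7$ on an interval of length $\gg_\epsilon1$. Take $A=T^{-1}(S\cap(0,T))$ and suppose $\meas A\ge\frac13+\frac\epsilon6$. Since $A-A$ avoids $A$ and $-A$, we have
\[
 \meas(A-A)\le2-2\meas A\le4\meas A-\epsilon.
\]
Hence $S$ has density at least $\frac12+\frac\epsilon7$ on an interval $I$ of length $\gg_\epsilon T$. But for a fixed $s\in S$ the sets $S$ and $S+s$ are disjoint, so $\meas(S\cap I)\le(|I|+s)/2$. This is a contradiction for large $T$, and \eqref{eq:23} follows.
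\end{proof}

Theorem \ref{thm:main} comes from the case $k=3$ of a result on longer strings of consecutive primes.

\begin{theorem}\label{thm:windows}
Fix disjoint intervals $I_1,\dots,I_k\subseteq(0,T]$ of positive length. For all large $N$ there are $\gg N$ integers $n\in[N,2N]$ with the following two properties. Every prime in $(n,n+T\log N]$ lies in one of the windows $n+I_i\log N$, and more than $k/3$ of these windows contain a prime.
\end{theorem}

\section{Notation}

Throughout, $N\to\infty$ and $L=\log N$. The set of primes is $\PP$, and $P^-(n)$ is the least prime factor of $n$. We write $e(t)=\exp(2\pi it)$, $t_+=\max(t,0)$, $t^-=\max(-t,0)$, and $n\sim M$ for $M<n\le2M$. The distance from $t$ to $\mathbb Z$ is $\|t\|$. A starred sum runs over distinct integers.

Fix a smooth $\psi\ge0$ supported in $[1,2]$ with $\int\psi=1$, and put
\[
 \EE f=\frac1N\sum_n\psi(n/N)f(n).
\]
For a smooth compactly supported function $F$ on $[0,\infty)$, let
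\[
 \lambda_F(n)=\sum_{d\mid n}\mu(d)F\Big(\frac{\log d}{L}\Big).
\]
Fourier inversion gives a rapidly decreasing function $\widehat F$ with
\begin{equation}\label{eq:fourier}
 F(t)=\int_{\mathbb R}\widehat F(\tau)e^{-st}\,d\tau\qquad(t\ge0,\ s=1+i\tau).
\end{equation}

\section{Outline of the proof}

We weight the integers $n$ so that each window contains a large number $\rho$ of primes on average, while the rest of $(n,n+TL]$ contains almost none. The weight is of the kind used in \cite{OAI,Lau} and has bounded second moment, which is why we obtain a positive proportion. The task is then to show that each window contains a prime with probability greater than $1/3$. The approach of \cite{BFM,Pin,Mer} would need an upper bound for prime pairs with a constant below $3$. We avoid counting prime pairs.

Let $w$ be a divisor sum that equals $1$ on primes but may be negative elsewhere. Let $m(w)/L$ and $m(w^-)/L$ be the mean values of $w$ and $w^-$. Suppose the sum of $w$ over a window is almost always close to its mean $\rho m(w)$. The number of primes in the window is at most the sum of $w+w^-$, and it vanishes unless the window is occupied. Taking means, we find that the window is occupied with probability at least about
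\[
 \frac{1-m(w^-)}{m(w)}.
\]
The use of the variance of sieve weights in very short intervals goes back to Friedlander \cite{Fri}, and Matom\"aki \cite{Mat} combined it with bounds for Kloosterman sums. The separate payment for $w^-$ is in the spirit of Chen's switching principle, which is used in \cite{Mer}.

We take $w=\lambda_F\lambda_G$ with $F\approx(1-2t)_+$ and $G\approx(1-8t)_+$. By the symmetry $d\leftrightarrow n/d$, the first factor essentially vanishes on composite numbers with an odd number of prime factors. The second factor damps the numbers with small prime factors. In Section \ref{sec:weight} we show that $m(w)\approx2$ and $m(w^-)<1/3$. The weight has level $5/8$, and in Section \ref{sec:corr} we handle its correlations by means of Pascadi's estimates \cite{Pas1}. Section \ref{sec:tilt} constructs the weight on $n$.

\section{A signed sieve weight}\label{sec:weight}

\subsection{Preliminaries}
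A \emph{pattern} is a finite multiset $x=\{x_1\le\dots\le x_k\}$ of positive reals. It models the logarithms of the prime factors of an integer. Write $\#x=k$ and $|x|=\sum x_i$. Let $\nu$ be the measure $\prod dx_i/x_i$ on patterns, with mass $1$ at the empty pattern. Then
\[
 \int_{\#x=k}\prod_i g(x_i)\,d\nu=\frac1{k!}\Big(\int_0^\infty g(t)\frac{dt}t\Big)^k,\qquad
 \int\sum_{\ee\subseteq x}f(\ee,x\setminus\ee)\,d\nu(x)=\iint f\,d\nu\,d\nu .
\]
Let $m_\sigma$ be the measure $dx_1\cdots dx_{k-1}/(x_1\cdots x_k)$ on the patterns with $|x|=\sigma$, so that $d\nu=dm_\sigma\,d\sigma$. Put $m=m_1$. Dilation by $\sigma$ carries $m$ to $\sigma m_\sigma$. We write $m_\sigma(f;\mathcal A)$ for the integral of $f$ over $\mathcal A$.

Define
\[
 \Lambda_F(x)=\sum_{\ee\subseteq x}(-1)^{\#\ee}F(|\ee|).
\]
We write $\Lambda_u$ when $F(t)=(u-t)_+$, and $M_u$ when $F(t)=\one_{t\le u}$. For all patterns $\ee,y$,
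\begin{equation}\label{eq:split}
 \Lambda_u(\ee\cup y)=\sum_{d\subseteq y}(-1)^{\#d}\Lambda_{u-|d|}(\ee)=\int_0^uM_v(\ee)M_{u-v}(y)\,dv.
\end{equation}
If $\#x\ge2$, then $\Lambda_F(x)=0$ for linear $F$. Hence
\begin{equation}\label{eq:sym}
 \Lambda_u(x)=(-1)^{\#x}\Lambda_{|x|-u}(x),\qquad \Lambda_u(x)=0\ \text{ unless }0<u<|x|.
\end{equation}
The two smallest parts of $x$ give the trapezoid
\[
 V(u)=\Lambda_u(\{x_1,x_2\})=\min(u,\,x_1,\,x_1+x_2-u)_+.
\]
It is $x_1x_2$ times the density of a sum of independent uniform variables on $[0,x_1]$ and $[0,x_2]$.

\begin{lemma}\label{lem:basic}
\textup{(i)} If $P$ is a nonempty product of functions $\Lambda_F$ with $F$ smooth and compactly supported, then $m(C^{\#x}|P|)<\infty$ for every $C\ge1$.

\textup{(ii)} For Lipschitz $F,G$ we have $m_\sigma(\Lambda_F\Lambda_G)=\int_0^\sigma F'G'$.

\textup{(iii)} For almost all $u\in(0,\sigma)$ we have, as power series in $z$,
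\[
 \sum_{k\ge1}z^km_\sigma(M_u;\#x=k)=\frac{\sin\pi z}{\pi\sigma}\Big(\frac{\sigma-u}u\Big)^z.
\]
\end{lemma}

\begin{proof}
(i) By \eqref{eq:fourier}, $|\Lambda_F(x)|\le\int|\widehat F(\tau)|\prod_i\min(2,|s|x_i)\,d\tau$. For $g\ge0$, inserting $1=\sum x_i$ gives
\[
 m\Big(\prod_i g(x_i)\Big)\le(\sup g)\exp\int_0^1g(t)\frac{dt}t.
\]
For $g(t)=C\min(2,|s|t)^\ell$ this is $\ll|s|^{O(1)}$, which suffices.

(ii) For $z>0$, Frullani's integral gives
\[
 \int_{x\ne\emptyset}e^{-z|x|}\prod_i(1-e^{-sx_i})(1-e^{-s'x_i})\,d\nu=\frac{(z+s)(z+s')}{z(z+s+s')}-1=\frac{ss'}{z(z+s+s')}.
\]
This is the Laplace transform of $\sigma\mapsto\int_0^\sigma ss'e^{-(s+s')t}dt$. The claim for smooth $F,G$ follows from \eqref{eq:fourier}. The general case follows by approximating $F'$ and $G'$ in $L^2[0,\sigma]$.

(iii) For fixed $k$ the integrals converge absolutely, since $M_u(x)=0$ unless a subsum of $x$ lies within $x_1$ of $u$. Multiply both sides by $e^{-su-s'(\sigma-u)}$, with $s>s'>0$, and integrate over $0<u<\sigma<\infty$. The left side becomes
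\[
 \frac1{s-s'}\int_{x\ne\emptyset}z^{\#x}\prod_i(e^{-s'x_i}-e^{-sx_i})\,d\nu=\frac{(s/s')^z-1}{s-s'}.
\]
The right side becomes $\frac{\sin\pi z}\pi\int_0^\infty\frac{r^z\,dr}{(1+r)(s+s'r)}$, which has the same value. The identity therefore holds almost everywhere, and by dilation it holds for each $\sigma$.
\end{proof}

The aim of this section is the following result.

\begin{proposition}\label{prop:weight}
There are $\delta\in(0,\frac1{16})$ and smooth functions $F,G$, supported in $[0,\frac12-\delta]$ and $[0,\frac18-\delta]$ respectively, such that $F(0)=G(0)=1$ and $w=\Lambda_F\Lambda_G$ satisfies
\[
 m(w)>0,\qquad m(w)+3m(w^-)<3.
\]
\end{proposition}

\subsection{Key estimates}
On patterns with $|x|=1$, put
\[
 a=2\Lambda_{1/2},\qquad b=8\Lambda_{1/8},\qquad S_k=m(ab;\#x=k).
\]
Let $\mathcal E$ be the set of patterns with an even number of parts, all less than $1/2$. By \eqref{eq:split} and \eqref{eq:sym}, if $\#x\ge3$ then $a(x)=0$ unless $x\in\mathcal E$. The decimal constants below come from closed forms, convergent series or one-dimensional quadratures.

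\begin{lemma}\label{lem:signed}
We have $1+S_2-S_4+S_6<2.5479$.
\end{lemma}

\begin{proof}
Expand $b$ as a sum over $\ee\subseteq x$, and write $a$ by the integral in \eqref{eq:split}. Apply Lemma \ref{lem:basic}(iii) to $x\setminus\ee$. If $\ee\ne\emptyset$, apply it also to $\ee$, with $-z$ in place of $z$, and put $|\ee|=r$, $v=r(1+t)/2$. With
\[
 y=2\artanh t,\qquad\kappa=\frac r{1-r},\qquad\vartheta=2\artanh(\kappa t),\qquad d\omega=\frac{2(1-8r)}{1-r}\,dr,
\]
the result is
\[
 \sum_kS_kz^k=\frac{\sin\pi z}\pi\int_0^1e^{zy}\,dt-\Big(\frac{\sin\pi z}\pi\Big)^2\int_0^{1/8}\!\!\int_0^1\cosh\big(z(y+\vartheta)\big)\,dt\,d\omega.
\]
Let $A_k$ be the coefficient of $z^k$ in the first term. Since $\int_0^1y^n\,dt=2\,n!\sum_{j\ge1}(-1)^{j-1}j^{-n}$, we have
\[
 A_2=2\log2,\quad A_4=\tfrac32\zeta(3)-\tfrac{\pi^2}3\log2,\quad A_6=\tfrac{15}8\zeta(5)-\tfrac{\pi^2}4\zeta(3)+\tfrac{\pi^4}{60}\log2.
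\]
Thus $A_2-A_4+A_6<1.96717$. Writing $J_n=\iint(y+\vartheta)^n\,dt\,d\omega/n!$, we get
\[
 S_2-S_4+S_6=A_2-A_4+A_6-\big(1+\tfrac{\pi^2}3+\tfrac{2\pi^4}{45}\big)J_0+\big(1+\tfrac{\pi^2}3\big)J_2-J_4.
\]
Put $K_n=\int\kappa^n\,d\omega$ and $l=\log\frac87$. Then
\[
 K_0=2-14l>0.13056,\quad K_1=30l-4<0.005942,\quad K_2=\tfrac{43}7-46l<0.000414.
\]
As $\kappa\le\frac17$, we have $2\kappa t\le\vartheta\le2.014\kappa t$. The integrals of $ty$, $ty^3$ and $t^2y^2$ over $[0,1]$ are $1$, $\pi^2$ and $\frac43+\frac{\pi^2}9$. Hence $J_0=K_0$ and
\[
 J_2\le\tfrac{\pi^2}6K_0+2.014K_1+0.677K_2,\qquad J_4\ge\tfrac{7\pi^4}{360}K_0+\tfrac{\pi^2}3K_1+2.42K_2.
\]
The quantity in the lemma is therefore at most
\[
 2.96717-\big(1+\tfrac{\pi^2}6+\tfrac{\pi^4}{120}\big)K_0+5.35K_1+0.49K_2<2.5479.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:a}
We have $m(a^2;\#x\ge8)<0.0386$ and $m(a^2;\#x=4)>0.137$.
\end{lemma}

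\begin{proof}
Let $\#x=k\ge2$ be even. Fourier inversion in $u$ gives
\[
 2\Lambda_{|x|/2}(x)=\pm\frac1\pi\int_0^\infty\prod_i2\sin(\tau x_i)\,\frac{d\tau}{\tau^2}.
\]
Square this and integrate against $e^{-|x|}d\nu$. By dilation the left side gives $m(a^2;\#x=k)$. On the right put $p=\tau+\tau'$, $q=|\tau-\tau'|$ and
\[
 l=\int_0^\infty4\sin(\tau t)\sin(\tau't)e^{-t}\frac{dt}t=\log\frac{1+p^2}{1+q^2}.
\]
Changing variables from $p$ to $l$ and integrating over $q$, we obtain
\begin{align*}
 m(a^2;\#x=k)&=\frac{16}{\pi^2}\iint_{p>q>0}\frac{l^k}{k!}\frac{dp\,dq}{(p^2-q^2)^2}
 =\frac8{\pi^2}\int_0^\infty\frac{l^k}{k!}\frac{e^l\artanh(e^{-l/2})}{(e^l-1)^2}\,dl\\
 &=\frac8{\pi^2}\sum_{n\ge1}\frac1{(n+\frac12)^{k+1}}\sum_{0\le j<n}\frac{n-j}{2j+1}.
\end{align*}
For $k=4$ this is $0.137\ldots$, and its sum over even $k\ge8$ is $0.03859\ldots$.
\end{proof}

For the next two lemmas we dilate by $8$. Thus $|x|=8$, the measure $m$ becomes $8m_8$, and
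\[
 a=\tfrac14\Lambda_4,\qquad b=\Lambda_1.
\]
Patterns in $\mathcal E$ now have all parts less than $4$. Let $\ee$ consist of the parts of $x$ less than $1$, and put $j=\#\ee$, $s=|\ee|$. Then $b=\Lambda_1(\ee)$. For $j=0,1,2$ this equals $1$, $x_1$, $(s-1)_+$ respectively. Over the patterns $\ee$ with $j=2$ we have
\begin{equation}\label{eq:j2}
 \int b\,d\nu=1-\frac{\pi^2}{12},\quad\int bs\,d\nu=\frac14,\quad\int b^2d\nu=\frac{\pi^2}{12}-\frac34,\quad\int b^2s\,d\nu=\frac19.
\end{equation}

Let $D_r(\sigma)$ be the $m_\sigma$-measure of the patterns with $r$ parts, all in $[1,4)$. Then
\[
 D_1(\sigma)=\frac{\one_{[1,4)}(\sigma)}\sigma,\qquad D_r(\sigma)=\frac1\sigma\int_1^4D_{r-1}(\sigma-t)\,dt.
\]
In particular $\sigma D_2(\sigma)$ equals $\log(\sigma-1)$ on $[2,5]$ and $\log\frac4{\sigma-4}$ on $[5,8]$. Quadrature gives the following rounded values.
\[
\begin{array}{c|ccccccccc}
\sigma&4&4.5&5&5.5&6&6.5&7&7.5&8\\\hline
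D_3&.0368&.0603&.0812&.0990&.1139&.1152&.1030&.0857&.0670\\
D_4&0&.0006&.0030&.0071&.0125&.0185&.0248&&.0339\\
D_5&&&0&&&&.0012&.0021&.0033
\end{array}
\]
The bounds that we use are
\begin{equation}\label{eq:D}
\begin{gathered}
 D_3>0.081\text{ on }[5,6],\quad D_3>0.1029\text{ on }[6,7],\quad D_4(\sigma)>0.012(\sigma-5)\text{ on }[6,7],\\
 8D_4(8)>0.2712,\quad8\int_0^1tD_3(8-t)\,dt>0.3655,\quad\int_0^1tD_5(8-t)\,dt>0.00089.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:b}
We have $m(b^2;\,x\in\mathcal E,\ \#x\ge6)<0.2352$.
\end{lemma}

\begin{proof}
For $|x|=\sigma$ we have $(-1)^{\#x}\Lambda_F=\Lambda_{F(\sigma-\cdot)}$. So by Lemma \ref{lem:basic}(ii), $m_\sigma(\Lambda_1^2;\#x\text{ odd})$ equals $\sigma$, $(3-\sigma)/2$ and $1/2$ on $(0,1]$, $[1,2]$ and $[2,\infty)$ respectively. Likewise $m(b^2;\#x\text{ even})=4$. Removing the patterns with a part of size at least $4$ leaves
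\begin{align*}
 m(b^2;\mathcal E)&=4-8\int_0^4\frac{m_\sigma(\Lambda_1^2;\#x\text{ odd})}{8-\sigma}\,d\sigma\\
 &=8-64\log\tfrac87+20\log\tfrac76-4\log\tfrac32<0.9152.
\end{align*}
By \eqref{eq:D}, the four-part patterns with $j=0$ and $j=1$ contribute more than $0.2712$ and $0.3655$. Those with $j=2$ contribute $8\int b^2D_2(8-s)\,d\nu$, which exceeds $0.0433$ by \eqref{eq:j2} and Jensen's inequality. Subtracting these three amounts proves the lemma.
\end{proof}

\begin{lemma}\label{lem:six}
We have $m\big(2(ab)^--\tfrac14b^2;\ x\in\mathcal E,\ \#x=6\big)<0.0208$.
\end{lemma}

\begin{proof}
We divide the integral according to $j$, which is at most $5$.

\emph{The case $j\le2$.} Here $b\ge0$. Apply \eqref{eq:split} to the two smallest parts. For $3\le i\le5$ we have $x_1+x_2+x_i\le4$, so $V(4-x_i)=0$. By symmetry,
\[
 2a=\sum_{i=3}^5V(4-x_i-x_6)-V(4-x_6).
\]
If $x_6\le x_4+x_5$, the term $i=3$ is at least $V(4-x_6)$, because $V$ is symmetric and unimodal. Hence $a<0$ forces $x_6>2$. In all cases $2a^-\le V(v)\le v_+$, where $v=4-x_3-x_4-x_5$. Note that $x_6=4+v-x_1-x_2$.

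For $c\ge1$, the triples with sum $4-v$ and all parts at least $c$ have $m_{4-v}$-measure at most $(4-v-3c)_+^2/(12(2-v))$. If $j=2$, take $c=1$ and use $1/x_6\le1/(4-s)\le(s+1)/6$, valid for $1\le s\le2$. If $j\le1$, take $c=x_2$ and use $b\le x_1$ and $x_6>2$. By \eqref{eq:j2}, the integral of $2(ab)^-$ is at most
\[
 \frac86\Big(\frac54-\frac{\pi^2}{12}\Big)\int_0^1\frac{v(1-v)^2}{12(2-v)}\,dv+4\int_0^1\frac{v(1-v)^3}{108(2-v)}\,dv<0.00365.
\]
By \eqref{eq:j2} and \eqref{eq:D}, the integral of $b^2/4$ is at least
\[
 0.024\int_{j=2}b^2(3-s)\,d\nu+2\int_0^1tD_5(8-t)\,dt>0.00433.
\]
This case contributes less than $-0.0006$.

\emph{The case $j=3$.} Now $\Lambda_u(\ee)=V(u)-V(u-x_3)$, which is nonnegative for $u\le s/2$ and nonpositive for $u\ge s/2$. Also $2a=-\sum_{i=4}^6\Lambda_{4-x_i}(\ee)$. The contribution is therefore at most
\begin{equation}\label{eq:j3}
 \int\Big(8\int\big(b\Lambda_u(\ee)\big)_+\frac{D_2(4-s+u)}{4-u}\,du-2b^2D_3(8-s)\Big)d\nu(\ee).
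\end{equation}
We have $b=0$ for $s\le1$.

Suppose $1<s<2$. Then
\[
 b=\tfrac12\Lambda_1(\ee\cup\{2-s\})=-\min(x_1,\,2-s,\,1-x_3,\,s-1).
\]
The first expression and dilation show that $\int b^2d\nu=\frac14m(a^2;\#x=4)$ over this range. By Lemma \ref{lem:a} and \eqref{eq:D}, the subtracted term in \eqref{eq:j3} exceeds $0.00704$. In the first term we use
\[
 (b\Lambda_u(\ee))_+\le|b|V(u-x_3),\qquad D_2(4-s+u)\le\frac{\log3}4,\qquad\frac1{4-u}\le\frac{1+(u-x_3)/2}{4-x_3},
\]
the last for $x_3\le u\le2$. The first term is then at most $2I\log3$, where
\begin{align*}
 I&=\int\frac{|b|\,(1+(x_1+x_2)/4)}{x_3(4-x_3)}\,dx_1\,dx_2\,dx_3\\
 &=\int_0^1\frac{(3z-1)_+^3(z+9)+(3z-2)_+^3(z+10)-(2z-1)_+^2(14z^2+104z-27)}{96z(4-z)}\,dz.
\end{align*}
Since $I<0.0072$, it is less than $0.01583$.

Suppose $2\le s<3$. Then $b=s-2$, and only $u\le s/2$ matters. For such $u$ the fraction in \eqref{eq:j3} is at most $\max_{\sigma\ge2}\sigma^{-2}\log(\sigma-1)<0.0773$. So the first term is at most
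\[
 8\cdot0.0773\int_{2/3}^1\frac{(3z-2)^3}{12z}\,dz<0.00462.
\]
As $x_1x_2x_3\le s^3/27$, the subtracted term is at least
\[
 0.162\int_2^3\frac{27(s-2)^2(3-s)^2}{12s^3}\,ds>0.00077.
\]
Altogether the case $j=3$ contributes less than $0.0127$.

\emph{The case $j=4$.} Here $4a=-\Lambda_{4-x_5}(\ee)-\Lambda_{4-x_6}(\ee)$ and
\[
 \Lambda_u(\ee)=\big(V(u)+V(u-x_3-x_4)\big)-\big(V(u-x_3)+V(u-x_4)\big).
\]
Each bracket has integral $2x_1x_2$. Let $\Delta$ be the mean of $D_1(4-u)D_1(4-s+u)$, weighted by the first bracket if $b\ge0$ and by the second if $b<0$. The contribution is at most $\int H\,d\nu(\ee)$, where
\begin{equation}\label{eq:j4}
 H=8|b|x_1x_2\Delta-2b^2D_2(8-s)\le\frac{8\Delta^2}{D_2(8-s)}\,x_1^2x_2^2.
\end{equation}
If $b=0$, and in particular if $s\le1$, then $H=0$. If $x_1+x_2\ge1$, then $b=s-3$.

Let $1<s\le3$, and put $c=4-s/2$ and $\tau=u-s/2$. The function being averaged is $1/(c^2-\tau^2)$. If $b>0$, then necessarily $x_3+x_4<1$, so $s<2$; in this case we use $\Delta\le1/(16-4s)$. If $b<0$, then $|\tau|\le1$ on the support of the second bracket, and $\tau^2$ has mean
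\[
 \tfrac14(x_4-x_3)^2+\tfrac1{12}(x_1^2+x_2^2)\le\tfrac14.
\]
Hence $\Delta\le(c^2-\frac34)/(c^2(c^2-1))$. In both cases the resulting explicit function of $s$ gives
\[
 8\Delta^2/D_2(8-s)\le f(s),\qquad f(s)=1.63-0.273s.
\]

For $3<s<4$ we have $b=s-3\le x_1x_2$, $\Delta\le1/(7-s)$ and $x_3x_4\ge s^2/16$. So
\[
 \frac{H-f(s)x_1^2x_2^2}{x_1x_2x_3x_4}\le(s-3)\Big(\frac8{7-s}-f(s)\Big)\frac{16}{s^2}\le2.13(s-3).
\]
Now $f>0$ on $[0,4]$. The measure $x_1^2x_2^2\,d\nu$ has mass $1/128$, and the mean of $s$ under it is $172/75$. Also $\int(s-3)_+\,dx=1/2880$. The case $j=4$ thus contributes at most
\[
 \frac{f(172/75)}{128}+\frac{2.13}{2880}<0.0086.
\]

\emph{The case $j=5$.} Here $4<s<5$, $b=s-4$ and $a=-(s-4)/2$. Since $x_1\cdots x_5\ge s-4$ and $x_6>3$, the contribution is at most $8/(3\cdot5!\cdot6!)<0.0001$.

Adding the four cases proves the lemma.
\end{proof}

\begin{proof}[Deduction of Proposition \ref{prop:weight}]
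We return to $|x|=1$. We have $S_1=1$, and $ab\ge0$ when $\#x=2$. When $\#x=4$ we have $a=-4V(\frac12-x_3)\le0$. If this is nonzero, then $x_3>\frac16$, and so $b\ge0$. For $\#x=6$ write $|ab|=ab+2(ab)^-$. For $\#x\ge8$ use $|ab|\le a^2+\frac14b^2\one_{\mathcal E}$. Lemmas \ref{lem:signed}--\ref{lem:six} give
\[
 m(|ab|)<2.5479+0.0386+\tfrac14\cdot0.2352+0.0208=2.6661<\tfrac83.
\]
By Lemma \ref{lem:basic}(ii), $m(ab)=2$. Hence $m((ab)^-)<\frac13$.

Choose $\delta$ small, and choose $F,G$ with the required supports and values at $0$, with derivatives close in $L^2$ to those of $(1-2t)_+$ and $(1-8t)_+$. By Lemma \ref{lem:basic}(ii) and Cauchy--Schwarz, $m(|w-ab|)$ can be made as small as we please.
\end{proof}

From now on $\delta,F,G$ are fixed, and on integers we write $w=\lambda_F\lambda_G$.

\section{Correlations of sieve weights}\label{sec:corr}

\subsection{Beyond level one half}
We use Pascadi's refinement of \cite[Theorem 12]{DI}. The following is \cite[Corollary 18]{Pas1} for the sequences of \cite[Theorem 3]{Pas1}. Similar sums are treated in \cite{Pas2}.

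\begin{lemma}[Pascadi]\label{lem:pas}
Let $R,S,M\ge\frac12$ and $C,D,E,K\gg1$, with $RS\gg E^2$ and $M\ll KE$. Let $\gamma\in\mathbb R$, and let $\Phi,\Psi$ be fixed smooth functions with compact support in $(0,\infty)$. For each pair $(r,s)$ in a set of coprime pairs with $r\sim R$ and $s\sim S$, choose coprime integers $\ell,\ell'\asymp E$ and put
\[
 c_{n,r,s}=\sum_{k\ell'-k'\ell=n}\Phi(k/K)\Phi(k'/K)e((k-k')\gamma).
\]
Then for every $\epsilon>0$,
\[
 \sum_{r,s}\bigg|\sum_{n\sim M}c_{n,r,s}\sum_{\substack{c,d\\(rd,sc)=1}}\Psi\Big(\frac cC\Big)\Psi\Big(\frac dD\Big)e\Big(\pm n\frac{\overline{rd}}{sc}\Big)\bigg|\ll_\epsilon(RSMCDK)^\epsilon(RS)^{1/2}\mathcal A\,\mathcal I,
\]
where
\begin{gather*}
 \mathcal A^2=\max_{r,s}\sum_{n\sim M}|c_{n,r,s}|^2+M\Big(\frac KE+\frac{K^2}{E^2}\Big),\\
 \mathcal I^2=D^2MR+\Big(1+\frac{C^2}{R^2SY}\Big)^{7/32}CS(C+DR)(RS+M),\\
 Y=\max\Big(1,\ \frac{MK}{(K+E)E\,\min_{t\in\mathbb N}(t+K\|t\gamma\|)}\Big).
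\end{gather*}
\end{lemma}

\begin{proposition}\label{prop:corr}
There is an $\eta_0\in(0,\frac1{10})$ such that, uniformly for $1\le q,|h|\le N^{\eta_0}$ and all $n_0$,
\[
 \EE\big(\one_{n\equiv n_0\,(q)}\,w(n)w(n+h)\big)
\]
differs by $O(N^{-3\eta_0})$ from the mean of the same periodic function of $n$ over a full period.
\end{proposition}

\begin{proof}
In this proof $U\lesssim U'$ means $U\ll N^{O(\eta_0)}U'$, with an absolute constant in the exponent. We show that the difference is $\lesssim N^{-\delta}$. This suffices when $\eta_0$ is small in terms of $\delta$.

\emph{Preparation.} The moduli in $w$ are least common multiples $[a,b]$ of squarefree integers. Write $b=gb'$ with $g\mid a$ and $(a,b')=1$, and separate $g$ from $b'$ by applying \eqref{eq:fourier} to $G$. It is then enough to treat the conditions $a_1b_1\mid n$ and $a_2b_2\mid n+h$, where
\[
 a_i\le N^{1/2-\delta},\qquad b_i\le N^{1/8-\delta},\qquad(a_i,b_i)=1,
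\]
and each of these four squarefree variables has its own coefficient of size $N^{o(1)}$.

Fix and remove the greatest common divisor of each variable with $qh$. This replaces the class modulo $q$ by at most one class to a modulus $Q\mid qh$. The congruences are now insoluble unless $(a_1b_1,a_2b_2)=1$, so we may take the four variables pairwise coprime.

Colour the primes independently and uniformly with four colours. The indicator of pairwise coprimality is $4^{\omega(a_1)+\omega(a_2)+\omega(b_1)+\omega(b_2)}$ times the probability that, for each $i$, all prime factors of the $i$th variable have colour $i$. Here $\omega$ counts prime factors. We may therefore assume that the four coefficient sequences are supported on integers built from four disjoint sets of primes not dividing $qh$. This is a form of a device of Fouvry \cite{Fou}.

Finally, fix the variables modulo $Q$, and restrict them to ranges $a_i\sim A_i$, $b_i\sim B_i$. By symmetry assume $A_2\le A_1$. Put $A=A_1A_2$ and $B=B_1B_2$.

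\emph{Poisson summation.} Let $d=a_1b_1a_2b_2$. The sum of $\psi(n/N)$ over the solutions of the congruences, minus its expected value, equals
\[
 \sum_{k\ne0}e(k\xi)\,e\Big(-hk\frac{\overline{Qa_1b_1}}{a_2b_2}\Big)\int\psi\Big(\frac{\theta Qd}N\Big)e(-k\theta)\,d\theta,
\]
where $\xi\in Q^{-1}\mathbb Z$ is fixed. Split the sum over $k$ smoothly into dyadic ranges. Those with $|k|>N^{\eta_0}QAB/N$ are negligible. The integral runs over $\theta\asymp N/(QAB)$, and Mellin inversion of $\psi$ separates the variables in $d$. Take $|hk|$ as the new variable $k$, detecting divisibility by $h$ with additive characters. It now suffices to prove $\mathcal S\lesssim ABN^{-\delta}$, where
\[
 \mathcal S=\sum_{a_1,a_2}\bigg|\sum_{\substack{b_1,b_2\\(Qa_1b_1,a_2b_2)=1}}\beta_1(b_1)\beta_2(b_2)\sum_k\Phi\Big(\frac kK\Big)e(k\gamma)\,e\Big(\pm k\frac{\overline{Qa_1b_1}}{a_2b_2}\Big)\bigg|.
\]
Here $\beta_i\lesssim1$, $1\ll K\lesssim AB/N\le B$, and $\min_t(t+K\|t\gamma\|)\lesssim1$.

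\emph{Cauchy--Schwarz.} Apply the Cauchy--Schwarz inequality in $a_1,a_2$, insert smooth majorants, and expand the square. This gives $\mathcal S^2\ll A\mathcal T$, where $\mathcal T$ involves second copies $b_1',b_2',k'$. Put
\[
 g_i=(b_i,b_i'),\quad r=Q[b_1,b_1'],\quad s=[b_2,b_2'],\quad\ell=\frac{b_1b_2}{g_1g_2},\quad\ell'=\frac{b_1'b_2'}{g_1g_2}.
\]
Because of the colouring, $(\ell,\ell')=1$ and the coprimality conditions amount to $(ra_1,sa_2)=1$. The phase is $e(\pm n\overline{ra_1}/(sa_2))$, where now $n=k\ell'-k'\ell$. By the divisor bound, the terms with $n=0$ contribute $\lesssim AKB\lesssim AB^2N^{-2\delta}$ to $\mathcal T$.

For the other terms, fix the sign of $n$ and dyadic ranges $g_i\sim G_i$, $r\sim R$, $s\sim S$, $|n|\sim M$. Call the resulting sum $\mathcal T'$. By symmetry we may take $n>0$. With $\Gamma=G_1G_2$ and $E=B/\Gamma$ we have
\[
 R\asymp QB_1^2/G_1,\qquad S\asymp B_2^2/G_2,\qquad\ell,\ell'\asymp E,\qquad M\ll KE\lesssim RS.
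\]
Each pair $(r,s)$ comes from $N^{o(1)}$ choices of the $b_i,b_i'$. Keep the choice giving the largest inner sum, and apply Lemma \ref{lem:pas} with $D=A_1$ and $C=A_2$.

Put $U=K(1+M/E)\ll K^2$. There are $O(U)$ pairs $k,k'$ with $n\sim M$, and each $n$ arises $O(1+K/E)$ times. As $K\lesssim B$, we get $\mathcal A^2\lesssim\Gamma U$ and $Y\gtrsim U/B$. Replacing the exponent $7/32$ by $1/2$, we find
\[
 \mathcal I^2\lesssim A_1^2B_1^2B^2+\Big(1+\frac{A_2\Gamma}{B_1(BU)^{1/2}}\Big)\frac{AB^4}{\Gamma^2}.
\]
Therefore
\begin{align*}
 |\mathcal T'|^2\lesssim B^2U\mathcal I^2&\lesssim B^2K^2(N^{7/4}+AB^4)+KAA_2B^{11/2}/B_1\\
 &\lesssim A^2B^4\Big(N^{-1/4}+\frac{AB^4}{N^2}+\frac{A_2B_1^{3/2}B_2^{5/2}}N\Big)\ll A^2B^4N^{-4\delta}.
\end{align*}
Thus $\mathcal T\lesssim AB^2N^{-2\delta}$, as required.
\end{proof}

\subsection{Averages over shifts}
A \emph{monomial} is a nonempty product $P=\lambda_{F_1}\cdots\lambda_{F_\ell}$ with fixed smooth $F_i$. Its \emph{level} is $\sum_i\sup\operatorname{supp}F_i$. A \emph{rough function} is a function $\Phi(\lambda_{F_1},\dots,\lambda_{F_\ell})\one_{P^-(n)>N^\zeta}$, with $\Phi$ locally Lipschitz and $\zeta\in(0,1)$ fixed. For $n\asymp N$, the indicator $\one_\PP$ is a rough function. In both cases we define $m(P)$ by replacing $\lambda_{F_i}$ with $\Lambda_{F_i}$, and the condition on $P^-(n)$ with $x_1>\zeta$.

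\begin{lemma}\label{lem:mean}
Every monomial $P$ satisfies $\EE(|P|\one_{P^-(n)\le N^\zeta})\ll_P\zeta^{1/2}/L$. Every monomial or rough function $P$ satisfies $L\,\EE P\to m(P)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:fourier} to each factor, and let $\Xi$ be the largest of the $|s|$. If $P^-(n)\le N^\zeta$, then
\[
 \prod_{p\mid n}\min\Big(2,\frac{\Xi\log p}L\Big)^\ell\le(\Xi\zeta)^{1/2}\prod_{p\mid n}g(p),\qquad g(p)=2^\ell\min\Big(1,\frac{\Xi\log p}L\Big)^{1/2}.
\]
By the standard bound for nonnegative multiplicative functions \cite[Theorem III.3.5]{Ten}, the last product has mean $\ll L^{-1}\exp(\sum_{p\le2N}g(p)/p)\ll\Xi^{O(1)}/L$. This proves the first claim. For rough functions the second claim follows from the prime number theorem. For monomials it follows on letting $\zeta\to0$, by the first claim and Lemma \ref{lem:basic}(i).
\end{proof}

\begin{lemma}\label{lem:shifts}
For fixed bounded intervals $J_1,\dots,J_r\subset(0,\infty)$ we have
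\[
 \sideset{}{^*}\sum_{h_i\in LJ_i}\EE\prod_{i=1}^rP_i(n+h_i)\longrightarrow\prod_{i=1}^r|J_i|\,m(P_i)
\]
in each of the following cases.
\begin{enumerate}
\item[(i)] The $P_i$ are monomials of total level less than $1$.
\item[(ii)] The $P_i$ are monomials, $P_1$ and $P_2$ each contain the factor $w$, and all remaining factors have total level at most $\eta_0$.
\item[(iii)] $P_1$ is a rough function, and the other $P_i$ are monomials of total level at most $\eta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow the Fourier method of \cite[\S4]{Poly}. Shifting the argument of $\psi$ by $O(L/N)$ causes a negligible error. In cases (i) and (ii), we may replace $\EE$ by the mean over a full period, with a power saving. In case (i) this follows by expanding the divisor sums. In case (ii) it follows from Proposition \ref{prop:corr}, since the remaining factors expand into $N^{\eta_0+o(1)}$ progressions with moduli at most $N^{\eta_0}$.

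Apply \eqref{eq:fourier} to every factor. Let $s_{il}$ be the variables attached to $P_i$, and put $g_i(p)=\prod_l(1-p^{-s_{il}/L})$. The periodic mean is the integral, against the Fourier transforms, of $\prod_pE_p$, where
\[
 E_p=\frac1p\sum_{n\bmod p}\ \prod_{i:\,p\mid n+h_i}g_i(p).
\]
This product is $\ll L^{O(1)}$, so we may assume that all $|s_{il}|\le L^{1/2}$. For $p>L^2$ we have $E_p=1+\sum_i(g_i(p)-1)/p$. For $p\le L^2$ we have
\[
 E_p=1-\frac{\nu_p}p+O\Big(\frac{\log p}{pL^{1/2}}\Big),
\]
where $\nu_p$ is the number of classes modulo $p$ occupied by the $h_i$. Let $\mathfrak S=\prod_p(1-\nu_p/p)(1-1/p)^{-r}$. It follows that
\[
 \prod_pE_p=(\mathfrak S+o(1))\prod_i\prod_p\Big(1+\frac{g_i(p)-1}p\Big).
\]
By comparison with the zeta function, the $i$th Euler product on the right is
\[
 \frac{1+o(1)}L\prod_{S\ne\emptyset}\Big(\sum_{l\in S}s_{il}\Big)^{(-1)^{|S|+1}}.
\]
The periodic mean is therefore $L^{-r}\big(\mathfrak S\prod_ic(P_i)+o(1+\mathfrak S)\big)$, where $c(P_i)$ depends only on $P_i$. Each $P_i$ has level less than $1$, so the case $r=1$ and Lemma \ref{lem:mean} show that $c(P_i)=m(P_i)$. In particular, for a single factor of level less than $1$,
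\begin{equation}\label{eq:first}
 m(\Lambda_{F_1})=\int\widehat F_1(\tau)s\,d\tau=-F_1'(0).
\end{equation}
Finally, $\mathfrak S$ has mean $1+o(1)$ over the shifts by Gallagher's theorem \cite{Gal}, whose proof applies to any box.

In case (iii) we use the estimate
\[
 \sum_{q\le N^{\eta_0}}\tau(q)^{C}\max_{(n_0,q)=1}\Big|\EE(P_1\one_{n\equiv n_0\,(q)})-\frac{\EE P_1}{\phi(q)}\Big|\ll_{C}L^{-C},
\]
valid for every $C>0$, where $\tau(q)$ is the divisor function. To prove it, discard the non-squarefree $n$, and cut the range of each of the $O(1)$ prime factors of $n$ into intervals of ratio $1+L^{-C'}$. On each box, $\psi(n/N)P_1(n)$ is constant up to $O(L^{-C'})$. Take $C'$ large and apply the Bombieri--Vinogradov theorem, for primes or for convolutions \cite[Theorem 0]{BFI}, to each box.

The main term is then $\EE P_1$ times an integral as above, with $E_p$ now an average over the classes with $p\nmid n+h_1$. For $p\le L^2$ its leading term is $(1-\nu_p/p)(1-1/p)^{-1}$. The same singular series appears, and we conclude by Lemma \ref{lem:mean} as before.
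\end{proof}

\section{A weighted substitute for the Erd\H os--Rankin construction}\label{sec:tilt}

The weight in the next lemma is a version of those of OpenAI \cite{OAI} and Lau \cite{Lau}, which build on the Maynard--Tao sieve \cite{May}. We give a direct construction.

\begin{lemma}\label{lem:tilt}
Let $(0,T]$ be partitioned into finitely many intervals $J$ of positive length. Let numbers $\rho_J\ge0$ and $\epsilon>0$ be given. For all large $N$ there is a function $\Omega\ge0$ with $\EE\Omega^2\ll1$ and $|\EE\Omega-1|<\epsilon$ such that
\begin{equation}\label{eq:tilt}
 \bigg|\EE\Big(\Omega(n)\sideset{}{^*}\sum_{h_1,\dots,h_r\in LJ}\ \prod_{i=1}^rv(n+h_i)\Big)-\big(\rho_J\,m(v)\big)^r\bigg|<\epsilon
\end{equation}
for each $J$, whenever $r=1$ and $v\in\{\one_\PP,w,w^-,w^2\}$, or $r=2$ and $v=w$.
\end{lemma}

\begin{proof}
Let $c$ be the step function equal to $(\rho_J/|J|)^{1/2}-1$ on $J$, and put $C=\int_0^Tc^2$. Fix a smooth function $0\le H\le1$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Let $0<\eta\le\eta_0/2$ and $R\in\mathbb N$ be constants to be chosen. For $1\le j\le R$ put
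\[
 t_j=2^{-j-1}\eta,\qquad\varphi_j=\frac1R\lambda_{H(\cdot/t_j)},\qquad\sigma_j=\frac1{R^2t_j}\int H'^2.
\]
By \eqref{eq:first} and Lemma \ref{lem:basic}(ii),
\begin{equation}\label{eq:orth}
 m(\varphi_j)=0,\qquad m(\varphi_j\varphi_{j'})=\sigma_j\one_{j=j'}.
\end{equation}
Define
\[
 W(n)=\sum_{\mathcal H\subseteq(0,TL]\cap\mathbb Z}\ \sum_{\substack{j:\,\mathcal H\to\{1,\dots,R\}\\\sum_ht_{j(h)}\le\eta}}\ \prod_{h\in\mathcal H}c(h/L)\,\varphi_{j(h)}(n+h),\qquad\Omega=e^{-C\sum_j\sigma_j}W^2.
\]
Only sets $\mathcal H$ of bounded size occur, and each term has total level at most $\eta$. Expanding the powers of $W$ and grouping equal shifts, we deduce from Lemma \ref{lem:shifts}(i) that
\begin{equation}\label{eq:fourth}
 \EE\Omega^2\ll1,\qquad\sum_{0<h\le TL}\EE\big(\Omega(n)^2\lambda_G(n+h)^2\big)\ll1.
\end{equation}

We next compute the limit, as $N\to\infty$, of the mean in \eqref{eq:tilt}. We allow $r=0$, which gives $\EE\Omega$. Suppose first that $v=w$, or that $r=1$ and $v$ is a rough function. Expand $W^2$ and apply Lemma \ref{lem:shifts}. By \eqref{eq:orth}, a term survives only if every shift other than $h_1,\dots,h_r$ that occurs in it does so in both copies of $W$, with the same index $j$. Summing over such a shift gives $C\sigma_j$.

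Let $Z_1,\dots,Z_R$ be independent Poisson variables with means $C\sigma_j$. Put $Z=\sum_jt_jZ_j$, and write $\mathbf E$ for expectation over these variables. The limit is then
\begin{equation}\label{eq:limit}
 \int_{J^r}\int\mathbf E(\Theta^2)\prod_{i=1}^rv(x^{(i)})\,dm(x^{(i)})\,dy_i,
\end{equation}
where
\[
 \Theta=\sum_{S\subseteq\{1,\dots,r\}}\ \sum_{\substack{j:\,S\to\{1,\dots,R\}\\Z+\sum_it_{j(i)}\le\eta}}\ \prod_{i\in S}c(y_i)\,\varphi_{j(i)}(x^{(i)}).
\]

This formula also holds for $r=1$ and $v\in\{w^-,w^2\}$. Indeed, it holds for the rough function $v\one_{P^-(n)>N^\zeta}$. Moreover $|v|\le|\lambda_G||P|$ for a monomial $P$. By Cauchy--Schwarz, \eqref{eq:fourth} and Lemma \ref{lem:mean}, the terms with $P^-(n+h)\le N^\zeta$ contribute $O(\zeta^{1/4})$. We let $\zeta\to0$ with $\eta$ and $R$ fixed.

It remains to estimate \eqref{eq:limit}. We always have $|\Theta|\le\prod_i(1+2^{\#x^{(i)}}\max|c|)$. Suppose that $Z\le\eta/2$ and that every part of every $x^{(i)}$ exceeds $\eta$. Then the size constraint in $\Theta$ holds automatically and $\varphi_j(x^{(i)})=1/R$, so $\Theta=\prod_i(1+c(y_i))$. Since $\mathbf EZ=CR^{-1}\int H'^2$, Markov's inequality shows that \eqref{eq:limit} equals
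\[
 \big(\rho_J\,m(v)\big)^r+O\Big(\frac1{R\eta}+m\big(4^{\#x}|v|;\,x_1\le\eta\big)\Big),
\]
with an implied constant independent of $\eta$ and $R$. By Lemma \ref{lem:basic}(i), the error is less than $\epsilon/2$ if we choose first $\eta$ small and then $R$ large.
\end{proof}

\section{Deduction of Theorems \ref{thm:main} and \ref{thm:windows}}

\subsection*{Deduction of Theorem \ref{thm:windows}}
By Proposition \ref{prop:weight} we can write
\[
 \frac{1-m(w^-)}{m(w)}=\frac13+3\gamma\qquad\text{with }\gamma>0.
\]
Apply Lemma \ref{lem:tilt} with $\rho_J=\rho$ on each $I_i$ and $\rho_J=0$ on the remaining intervals. Here $\rho$ is a large constant and $\epsilon$ a small one. Write $\EE_\Omega f=\EE(\Omega f)$.

Let $\pi_i(n)$, $X_i(n)$ and $Y_i(n)$ be the sums of $\one_\PP$, $w$ and $w^-$ over the window $n+LI_i$. Let $\pi_0(n)$ count the primes of $(n,n+TL]$ outside the windows. Then $\EE_\Omega\pi_0=O(\epsilon)$, and for $1\le i\le k$,
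\begin{gather*}
 \EE_\Omega\pi_i=\rho+O(\epsilon),\qquad\EE_\Omega Y_i=\rho\,m(w^-)+O(\epsilon),\\
 \EE_\Omega\big(X_i-\rho\,m(w)\big)^2=\rho\,m(w^2)+O(\rho^2\epsilon).
\end{gather*}
Since $w(p)=1$ for primes $p>N$, we have $\pi_i\le X_i+Y_i$. As $Y_i\ge0$, it follows that
\[
 \pi_i\le\rho\,m(w)\one_{\pi_i>0}+|X_i-\rho\,m(w)|+Y_i.
\]
Take means and use Cauchy--Schwarz. For $\rho$ large and $\epsilon$ small, this gives $\EE_\Omega\one_{\pi_i>0}\ge\frac13+2\gamma$.

Let $\mathcal G$ be the set of $n$ for which $\pi_0=0$ and more than $k/3$ of $\pi_1,\dots,\pi_k$ are positive. Then
\[
 \frac1k\sum_{i=1}^k\one_{\pi_i>0}\le\frac13+\pi_0+\one_{\mathcal G}.
\]
Hence $\EE_\Omega\one_{\mathcal G}\ge\gamma$ if $\epsilon$ is small enough. By Cauchy--Schwarz, $\EE\one_{\mathcal G}\ge\gamma^2/\EE\Omega^2\gg1$. \qed

\subsection*{Deduction of Theorem \ref{thm:main}}
After moving the $\beta_i$ slightly and decreasing $\epsilon$, we may assume that $\beta_2-\beta_1$ and $\beta_3-\beta_2$ exceed $\epsilon$. After a translation we may assume $\beta_1=0$. Apply Theorem \ref{thm:windows} with
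\[
 I_i=(\beta_i,\beta_i+\epsilon/2],\qquad T=\beta_3+\epsilon,\qquad N=p_{\lfloor X\rfloor}/3.
\]
For each of the resulting $\gg N$ integers $n$, at least two windows contain primes, and no prime lies between the windows. So there are consecutive primes $p_l,p_{l+1}\in[N,3N]$ in different windows. For large $N$ they satisfy
\[
 \Big|\frac{d_l}{\log p_l}-(\beta_j-\beta_i)\Big|<\epsilon
\]
for some $i<j$. Each $l$ arises from $O(\log N)$ values of $n$. We obtain $\gg N/\log N\gg X$ indices $l\le X$. \qed

\section{Concluding remarks}

The constants in Corollary \ref{cor} are the best that follow from the three-point property alone. The open set $\bigcup_{n\ge0}(3n+1,3n+2)$ contains no solution of $s+s'=s''$. It has density $1/3$, it fills half of $[0,2]$, and it contains the interval $(1,2)$.

We have not proved Erd\H os's conjecture, which would follow from Theorem \ref{thm:main} with two reals in place of three. For this our argument would need a weight with $m(w)+2m(w^-)<2$, that is, with $m(|w|)<2$. Here the parity problem intervenes. A sieve weight of level less than $1$ has the same total mass on integers with an even and with an odd number of prime factors. If it equals $1$ on primes, this forces $m(|w|)\ge2$.

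\end{document}
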